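\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\dft}{def}
\DeclareMathOperator{\cell}{cell}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calM}{\mathcal{M}}

\title{Common Packings with Filtering: The Approximation Threshold of Fully Dynamic Matroid Intersection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Matroid intersection asks for a largest set that is independent in two given matroids. We study this problem under element insertions and deletions, and show that the approximation threshold for polylogarithmically many oracle queries per update is exactly $1/2$.

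Using packings in a pair of matroids that resemble the base packings with filtering of Arkhipov and Kolmogorov, we maintain a $(1/2-\varepsilon)$-approximate common independent set deterministically. The algorithm makes $O(\varepsilon^{-4}\log^5(m/\varepsilon))$ independence queries per update in the worst case, where $m$ bounds the size of the ground set. To our knowledge, the best previous ratio with polylogarithmic update cost was $1/(4+\varepsilon)$, by a randomized algorithm with an amortized bound.

We also prove that maintaining a $(1/2+\varepsilon)$-approximate solution requires $m^{\Omega(1/\log\log m)}$ rank queries per update, for every fixed $\varepsilon>0$. This bound is unconditional. It holds for binary matroids, for randomized algorithms against an oblivious adversary, and for amortized cost.
\end{abstract}

\section{Introduction}

Let $M_1$ and $M_2$ be matroids on the same finite ground set $E$, with rank functions $r_1$ and $r_2$. A \emph{common independent set} is a subset of $E$ that is independent in both. We write $\mu$ for the largest size of such a set. Finding a set of this size is the \emph{matroid intersection} problem, which includes bipartite matching, branchings, and rainbow forests as special cases. Edmonds~\cite{edmonds} proved that
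\begin{equation}\label{eq:edmonds}
\mu=\min_{S\subseteq E}\bigl(r_1(S)+r_2(E\setminus S)\bigr).
\end{equation}
A common independent set is \emph{$\alpha$-approximate} if it has at least $\alpha\mu$ elements. Every maximal common independent set is $1/2$-approximate. In the static setting, ratio $1-\varepsilon$ can be reached with a nearly linear number of oracle queries~\cite{clssw}.

We use the dynamic model of de Vos and Grilnberger~\cite{devos}, with two matroids in place of one. The ground set starts empty and never has more than $m\ge2$ elements. A deletion restricts both matroids to the remaining elements. An insertion extends both matroids by one new element, in any way that preserves the ranks of the old sets. An algorithm accesses each matroid through an \emph{independence oracle} or the stronger \emph{rank oracle}, and it may only query subsets of the current ground set. After every update it outputs a common independent set. Its cost is the number of queries.

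For one matroid, this model admits efficient algorithms for minimum-weight bases, base packing and density~\cite{devos,ak}. For two matroids, the best bounds we know of come from dynamic submodular maximization~\cite{duetting,banihashem}, since $\mu$ is the maximum of the monotone submodular function $r_2$ over the independent sets of $M_1$. These bounds are listed in Table~\ref{tab:bounds}. They leave the best ratio for polylogarithmic update cost anywhere between $1/4$ and $1$. We show that it is $1/2$.

\begin{table}[htbp]
\centering
\caption{Queries per update for fully dynamic matroid intersection. Here $r$ bounds the rank of $M_1$.}
\label{tab:bounds}
\begin{tabular}{@{}llll@{}}
\toprule
Source & Ratio & Queries & Guarantee\\
\midrule
Recomputation with~\cite{clssw} & $1-\varepsilon$ & $O(\varepsilon^{-1}m\log m)$ & worst-case\\
D\"utting et al.~\cite{duetting} & $1/(4+\varepsilon)$ & $\mathrm{poly}(r,\log m,1/\varepsilon)$ & randomized, amortized\\
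Banihashem et al.~\cite{banihashem} & $1/(4+\varepsilon)$ & $\mathrm{poly}(\log m,1/\varepsilon)$ & randomized, amortized\\
Theorem~\ref{th:upper} & $1/2-\varepsilon$ & $O(\varepsilon^{-4}\log^5(m/\varepsilon))$ & deterministic, worst-case\\
Theorem~\ref{th:lower} & $1/2+\varepsilon$ & at least $m^{\Omega(1/\log\log m)}$ & randomized, amortized\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Our contribution}

\paragraph*{Dynamic matroid intersection.}
Our algorithm uses a filter that resembles the \emph{filtering} idea of Arkhipov and Kolmogorov~\cite{ak}. They withhold heavily used elements from a greedy base packing, so that no single update can affect many bases. We apply our filter to \emph{common packings}: multisets of elements that split into $k$ independent sets in each of the two matroids. The filter allows $O(1/\varepsilon)$ copies of any element. A packing with large $k$ therefore survives many deletions, which leaves time to recompute it in the background.

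A filtered packing need not be close to optimal, because the filter may block exactly the elements that matter. We therefore halve $k$ repeatedly, which gradually relaxes the filter, and refill the packing as we go. One dual certificate is carried through the halvings, so the factor $1/2$ is lost only once. This gives a deterministic $(1/2-\varepsilon)$-approximation with polylogarithmically many worst-case independence queries; see Theorem~\ref{th:upper}.

\paragraph*{A lower bound above one half.}
Theorem~\ref{th:lower} shows that every fixed ratio above $1/2$ requires $m^{\Omega(1/\log\log m)}$ rank queries per update. Hard instances for streaming matching do not give such a bound by themselves, since a dynamic algorithm can learn and remember every edge. We bundle many potential edges into one element of two binary matroids. A potential edge is usable only if two hidden bits, one in each matroid, are both equal to one. Finding usable edges then becomes a set intersection problem between the two oracles.

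The lower bound concerns algorithms that output a solution. We do not prove it for algorithms that only estimate $\mu$, and we do not know whether it can be raised to $m^{\Omega(1)}$.

\subsection{Background and related work}

\paragraph*{Dynamic matroids and packings.}
De Vos and Grilnberger~\cite{devos} maintain greedy base packings to estimate the packing and covering numbers of a matroid. Arkhipov and Kolmogorov~\cite{ak} introduced filtering to speed up the covering (density) algorithm. Both papers deal with one matroid. Our rule for placing an element in a packing descends from the forest decompositions of Nagamochi and Ibaraki~\cite{ni}. Our halving step uses a version of the auction algorithm of Blikstad and Tu~\cite{bt}, and we show that this version tolerates deletions while it runs.

\paragraph*{Dynamic submodular maximization.}
The closest earlier algorithm is that of Banihashem et al.~\cite{banihashem}, which removed the dependence on the rank from the $(4+\varepsilon)$-approximation of D\"utting et al.~\cite{duetting}. Chen and Peng~\cite{cp} proved a polynomial query lower bound above ratio $1/2$ for general monotone submodular functions under a cardinality constraint. That result does not cover our problem, since maximizing a rank function under a cardinality constraint amounts to maintaining one base.

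\paragraph*{Dynamic matching.}
In graphs, a $(1/2-\varepsilon)$-approximate matching can be maintained deterministically in polylogarithmic amortized~\cite{bhn} and worst-case~\cite{kiss} time. Rounding by repeated halving is also used in that literature~\cite{bk}. The \emph{size} of a maximum matching can be approximated beyond $1/2$ in polylogarithmic time~\cite{behnezhad,bksw}, and doing the same for the matching itself is a long-standing question. Theorem~\ref{th:lower} answers the matroid version of this question negatively. It implies no time bound for graphs, because an element of a partition matroid can be learned with $O(\log m)$ queries.

\paragraph*{Streaming and communication lower bounds.}
Our lower bound has three ingredients with clear precedents. Shifts along nearly orthogonal vectors come from the Ruzsa--Szemer\'edi graphs of Fischer et al.~\cite{fischer}, which were applied to streaming matching in~\cite{gkk,kapralov}. Assadi, Jiang and Xiang~\cite{ajx} showed that $1/2$ is optimal for single-pass semi-streaming matching, using constant-size objects called blueprints. Lemma~\ref{lem:template} is our counterpart of their optimal blueprint. We claim no novelty for it or for the use of random walks in its proof, which we include because we need a particular form of the statement. Finally, Lemma~\ref{lem:info} is an information bound for set intersection in the style of~\cite{bjks,bm}.

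\section{Dynamic matroid intersection}\label{sec:upper}

\begin{theorem}\label{th:upper}
For every $\varepsilon\in(0,1/2)$, there is a deterministic data structure that maintains a $(1/2-\varepsilon)$-approximate common independent set of two fully dynamic matroids. It makes $O(\varepsilon^{-4}\log^5(m/\varepsilon))$ independence queries per update in the worst case.
\end{theorem}

Let $c$ be the smallest power of two with $c\ge24/\varepsilon$, and put
\begin{equation}
K=c\cdot2^{\lceil\log_2m\rceil},\qquad s=1+\log_2K,\qquad h=cs.
\end{equation}
We run one instance of the algorithm for each $R\in\{1,2,4,\ldots,2^{\lceil\log_2m\rceil}\}$. In instance $R$, both matroids are truncated by declaring all sets with more than $R$ elements dependent. Until the last paragraph of this section we fix $R$, and $M_i$, $r_i$ and $\mu$ refer to the truncated matroids. An independent set $I$ \emph{spans} $e$ if $e\in I$ or $I+e$ is dependent. This can be tested with one query.

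\subsection{Common packings with filtering}

A \emph{$k$-packing} is a collection $X$ of copies of elements of $E$, together with two partitions
\[
X=I^1_1\sqcup\cdots\sqcup I^1_k=I^2_1\sqcup\cdots\sqcup I^2_k .
\]
Each \emph{layer} $I^i_j$ contains at most one copy of any element and is independent in $M_i$. The \emph{load} $L_e$ is the number of copies of $e$ in $X$, and we require $L_e\le c$. The \emph{value} of the packing is $\val(X)=|X|/k\le R$. A $1$-packing is just a common independent set. When an element is deleted, its copies are removed from all packings.

To \emph{offer} an element $e$ to a $k$-packing, repeat the following step until it stops.
\begin{itemize}
\item If $L_e=c$, stop. We say that $e$ is \emph{filtered}.
\item If $I^i_k$ spans $e$ in $M_i$ for some $i\in\{1,2\}$, stop. We say that $e$ is \emph{rejected by $M_i$}.
\item Otherwise, for each $i$ find an index $j_i$ such that $I^i_{j_i}$ does not span $e$, and either $j_i=1$ or $I^i_{j_i-1}$ spans $e$. Add a new copy of $e$ to $X$, and place it in $I^1_{j_1}$ and $I^2_{j_2}$.
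\end{itemize}
The spans of the layers need not be nested, but binary search still finds $j_i$. Start from the interval $[0,k]$, and keep an interval whose right endpoint is a layer not spanning $e$ and whose left endpoint is $0$ or a layer spanning $e$. One step thus takes $O(1+\log k)$ queries. We never let an update interrupt a step.

\paragraph*{Certificates.}
The following objects appear only in the analysis. A \emph{certificate} for a $k$-packing consists of two chains $E\supseteq F^i_1\supseteq\cdots\supseteq F^i_k$, for $i=1,2$, such that $F^i_j$ contains all elements with a copy in $I^i_j$. Its \emph{defect} is
\begin{equation}
\dft(X)=\max_{i\in\{1,2\}}\ \frac1k\sum_{j=1}^kr_i(F^i_j)-\val(X).
\end{equation}
An element $e$ is \emph{settled} if $L_e=c$ or $e\in F^1_k\cup F^2_k$. The empty packing with empty chains has defect zero.

\begin{lemma}\label{lem:offer}
A certificate of a $k$-packing can be maintained under offers and updates so that settled elements remain settled until they are deleted, and the following holds.
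\begin{enumerate}[label=(\alph*)]
\item No step of an offer increases the defect. When the offer of $e$ stops, $e$ is settled.
\item An insertion changes neither the value nor the defect. A deletion decreases the value by at most $c/k$ and increases the defect by at most $c/k$.
\item If $k=c$ and at most $a$ elements are unsettled, then $\mu\le2\val(X)+2\dft(X)+a$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) A filtered element is settled by definition. If $M_i$ rejects $e$, add $e$ to all sets $F^i_j$. Each of them contains $I^i_k$, which spans $e$, so no rank changes. If a copy of $e$ is placed, add $e$ to $F^i_1,\ldots,F^i_{j_i}$ for both $i$. For $j<j_i$, the set $F^i_j$ contains $I^i_{j_i-1}$, so its rank does not change. Hence $\sum_jr_i(F^i_j)$ grows by at most one, while $|X|$ grows by one.

(b) An insertion does not affect the ranks of old sets. On a deletion, remove the element from the chains. Ranks do not increase, and at most $c$ copies disappear.

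(c) When $k=c$, an element of load $c$ occurs in every layer, so it lies in $F^1_k$. Thus $F^1_k\cup F^2_k$ contains all settled elements, and $\mu\le r_1(F^1_k)+r_2(F^2_k)+a$. Since $F^i_k$ is the smallest set of its chain, $r_i(F^i_k)\le\val(X)+\dft(X)$.
\end{proof}

\subsection{Halving a packing}

Our computations are spread over many updates, and deleted elements cannot be queried. We therefore need a static algorithm that tolerates deletions.

\begin{lemma}\label{lem:auction}
Let $N_1,N_2$ be matroids on $n$ elements that have a common independent set of size $\nu$. There is a deterministic procedure with $O(h^2n)$ queries such that, if $d$ elements are deleted at arbitrary moments of its run, it returns a common independent set of surviving elements of size at least $\nu-2n/h-3d$. Each query tests whether an independent set of surviving elements spans a surviving element.
\end{lemma}

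We prove Lemma~\ref{lem:auction} in Appendix~\ref{app:auction}.

\begin{lemma}\label{lem:halve}
A $2k$-packing $X$ can be turned into a $k$-packing $X'\subseteq X$ with $O(h^2kR)$ queries. Suppose that $d$ elements are deleted during this computation, and let $\eta=4R/h+3cd/k$. Given a certificate for $X$, there is a certificate for $X'$ with
\begin{equation}
\val(X')\ge\val(X)-\eta
\qquad\text{and}\qquad
\dft(X')\le\dft(X)+\eta+\frac{R}{2k},
\end{equation}
where $\val(X)$ and $\dft(X)$ are taken at the start. Every surviving element that was settled and had no copy in $X$ is still settled.
\end{lemma}
\begin{proof}
Define a matroid $N_i$ on $X$ as the direct sum, over $j=1,\ldots,k$, of the restrictions of $M_i$ to $I^i_{2j-1}\cup I^i_{2j}$. Two copies of one element in the same summand are parallel. The odd layers together are independent in $N_i$, and so are the even layers. Hence every $S\subseteq X$ has rank at least $|S|/2$ in both matroids. By~\eqref{eq:edmonds}, they have a common independent set of size at least $|X|/2$.

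Apply Lemma~\ref{lem:auction} to $N_1,N_2$. Each query concerns one summand, so it costs at most one query to $M_i$. The result $X'$ is a $k$-packing whose layers are its intersections with the summands. We have $|X|\le2kR$, and at most $cd$ copies are deleted. Therefore $|X'|\ge|X|/2-4kR/h-3cd$, which is the bound on the value.

As the $j$-th set of the new $i$-th chain, take $F^i_{2j-1}$ without the deleted elements. It contains the new $j$-th layer. For $j=k$ it contains the surviving part of $F^i_{2k}$, which gives the last claim. Finally, at the start of the computation,
\[
\frac1k\sum_{j=1}^kr_i(F^i_{2j-1})-\frac1{2k}\sum_{j=1}^{2k}r_i(F^i_j)
=\frac1{2k}\sum_{j=1}^k\bigl(r_i(F^i_{2j-1})-r_i(F^i_{2j})\bigr)\le\frac R{2k},
\]
because the ranks along a chain are nonincreasing and lie in $[0,R]$. Deletions only lower the ranks, so the bound on the defect follows.
\end{proof}

\subsection{Maintaining the packings}

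\begin{proof}[Proof of Theorem~\ref{th:upper}]
Instance $R$ has $s$ \emph{stages}, indexed by $k=K,K/2,\ldots,1$. Stage $k$ holds a \emph{published} $k$-packing with a timestamp. Initially this packing is empty and its timestamp is $0$. A \emph{run} of stage $k$ that starts at update $t$ does the following.
\begin{itemize}
\item If $k=K$, it offers all elements present after update $t$ to an empty $K$-packing.
\item If $c\le k<K$, it takes a copy $X$ of the published packing of stage $2k$, whose timestamp we call $t'$, and halves it. To the result, it offers every element that had a copy in $X$ and every element inserted by updates $t'+1,\ldots,t$.
\item If $k<c$, it halves a copy of the published packing of stage $2k$, and makes no offers.
\end{itemize}
Offers of deleted elements are dropped. The result is published with timestamp $t$.

Let $\Delta_k=\max\{1,\lfloor kR/(ch)\rfloor\}$. Stage $k$ starts a run at each update $t$ divisible by $\Delta_k$. It spreads the run over updates $t,\ldots,t+\Delta_k-1$, and publishes the result at the last of them. Each update is first applied to all stored packings, and then the stages work in decreasing order of $k$. Once stage $k$ has processed an update, the number of updates since the timestamp of its published packing is at most
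\begin{equation}\label{eq:age}
2\Delta_k-2\le\frac{2kR}{ch}.
\end{equation}

\paragraph*{The number of queries.}
A run offers $O(kR)$ elements. For $k=K$ this holds because $m\le K$. For $k<K$ it follows from $|X|\le2kR$ and from~\eqref{eq:age} for stage $2k$. A run also places $O(kR)$ copies, since the packing never has more than $kR$ copies and loses at most $c(\Delta_k-1)\le kR$ to deletions. Each step of an offer either places a copy or ends the offer, and takes $O(s)$ queries. Together with the halving, a run makes $O(h^2kR)$ queries.

Since $\Delta_k\ge kR/(2ch)$, each stage makes $O(ch^3)$ queries per update. Summing over $s$ stages and $O(\log m)$ instances gives $O(c^4s^4\log m)=O(\varepsilon^{-4}\log^5(m/\varepsilon))$.

\paragraph*{The approximation ratio.}
Consider first the stages $k\ge c$. By downward induction on $k$, every surviving element inserted no later than the timestamp is settled in the published packing. Indeed, if such an element was offered in the run, Lemma~\ref{lem:offer}(a) applies. Otherwise it was settled in $X$ and had no copy there, and Lemma~\ref{lem:halve} applies.

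We next bound the defect. A deletion contributes $3c/k$ if it occurs during the halving, and at most $c/k$ otherwise. By~\eqref{eq:age}, all deletions since the start of the run contribute at most $6R/h$. Thus the defect of the published packing exceeds that of the input of its run by at most $10R/h+R/(2k)$. Let $s_1$ be the number of stages with $k\ge c$. By induction, the published packing $X_c$ of stage $c$ always has defect at most $10s_1R/h+R/c$. By~\eqref{eq:age}, it leaves at most $2R/h$ elements unsettled. Lemma~\ref{lem:offer}(c) gives
\[
\val(X_c)\ge\frac\mu2-\frac{11s_1R}{h}-\frac Rc .
\]

Now consider a stage $k<c$. The same count shows that the value of its published packing is at least the value of the input of its run minus $10R/h$. An update changes $\mu$ by at most one, so $\mu/2$ has grown by at most $R/h$ since the run started. Each of these $s-s_1$ stages therefore loses at most $11R/h$ more. The common independent set published by stage $1$ has size at least
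\[
\frac\mu2-\frac{11sR}h-\frac Rc=\frac\mu2-\frac{12R}c .
\]

Finally, let $\mu$ again denote the optimum of the original matroids, and output the largest set over all instances. If $\mu>0$, then some instance has $\mu\le R<2\mu$. Truncation does not change its optimum, so its set has size at least $(1/2-24/c)\mu\ge(1/2-\varepsilon)\mu$.
\end{proof}

\section{A lower bound above one half}\label{sec:lower}

\begin{theorem}\label{th:lower}
For every $\varepsilon\in(0,1/2]$ there is $\gamma>0$ such that the following holds for all sufficiently large $m$. Suppose that, on every fixed sequence of at most $m$ updates to two binary matroids, a randomized algorithm outputs after each update a set of expected size at least $(1/2+\varepsilon)\mu$. An output that is not a common independent set counts as empty. Then on some such sequence the algorithm makes at least $m^{\gamma/\log\log m}$ rank queries per update, amortized and in expectation.
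\end{theorem}

We construct one fixed sequence of insertions and deletions, and make only the vectors representing the elements random. At certain checkpoints, a solution can substantially exceed half of the optimum only by containing many elements that we call useful. We then show that such elements are expensive to find. Constants hidden by $O(\cdot)$ and $\Omega(\cdot)$ in this section depend on $\varepsilon$.

\subsection{Construction}

\paragraph*{A constant-size template.}
The next lemma describes a bipartite graph that grows in $P$ phases according to the base-$b$ digits of a scenario $\omega$. In each scenario the graph has a designated vertex cover. If an edge may connect two scenarios that agree up to its arrival, then the vertices outside the covers admit a matching almost as large as all the covers together.

\begin{lemma}\label{lem:template}
For every $\delta\in(0,1)$ there are integers $P,b\ge2$ and disjoint finite sets $A,B$ with the following property. Let $D=b^P$. For each $\omega\in\ZZ_D$ there are bipartite graphs $G_1(\omega),\ldots,G_P(\omega)$ with sides $A,B$ and a set $C(\omega)\subseteq A\cup B$ such that:
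\begin{enumerate}[label=(\roman*)]
\item $G_t(\omega)$ depends only on $\omega\bmod b^{t-1}$.
\item $C(\omega)$ is a vertex cover of every $G_t(\omega)$.
\item There is a family $\calM$ of pairwise disjoint pairs $\{(u,\omega),(v,\omega')\}$ with
\[
|\calM|\ge(1-\delta)\sum_{\omega\in\ZZ_D}|C(\omega)|>0 .
\]
Each pair has $u\in A\setminus C(\omega)$ and $v\in B\setminus C(\omega')$, and for some $t$ it satisfies $\omega\equiv\omega'\pmod{b^{t-1}}$ and $uv\in G_t(\omega)$.
\end{enumerate}
\end{lemma}

We prove Lemma~\ref{lem:template} in Appendix~\ref{app:template}. Fix such a template for $\delta=\varepsilon/4$, and let $\sigma$ be the average of $|C(\omega)|$. Fix an integer $H\ge4$ so large that $\beta=(1-3/H)^P$ satisfies
\begin{equation}\label{eq:H}
\beta\sigma\ge(1-\delta)\bigl(\beta\sigma+(1-\beta)|A\cup B|\bigr).
\end{equation}
All these quantities depend only on $\varepsilon$. The growing parameter is a large integer $\Lambda$. For $t=P,P-1,\ldots,1$, put
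\begin{equation}\label{eq:params}
W_t=T_{t+1}\cdots T_P,\qquad T_t=\Lambda^3W_t,\qquad N_t=T_tW_t,\qquad p_t=\frac1{\Lambda W_t},
\end{equation}
where $W_P=1$. Then $p_t^2N_t=\Lambda$, and $T:=T_1\cdots T_P=\Lambda^{O(1)}$.

\paragraph*{Directions and labels.}
By Hoeffding's inequality and a union bound, for some $d=O(\log\Lambda)$ there are vectors $w_1,\ldots,w_{T_1}\in\{-1,1\}^d$ with $|\langle w_j,w_{j'}\rangle|\le d/(DH)$ whenever $j\ne j'$. Let $Z=(\ZZ_{DHd})^d$. For $\zeta\in Z$ define
\[
\cell_j(\zeta)=\left\lfloor\frac{\langle\zeta,w_j\rangle\bmod DHd}{d}\right\rfloor\in\{0,\ldots,DH-1\}.
\]
For uniform $\zeta$, this number is uniform. For $0\le g<DH$ we have $\langle gw_j,w_j\rangle=gd$ and $|\langle gw_{j'},w_j\rangle|<d$ when $j'\neq j$. Hence, modulo $DH$,
\begin{equation}\label{eq:shift}
\cell_j(\zeta+gw_j)=\cell_j(\zeta)+g,
\qquad
\cell_j(\zeta+gw_{j'})\in\cell_j(\zeta)+\{-1,0,1\}\quad(j'\ne j).
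\end{equation}
The \emph{$j$-label} of $\zeta$ is \emph{blank} if $\cell_j(\zeta)$ is congruent to $-1$, $0$ or $1$ modulo $H$. Otherwise it is $\lfloor\cell_j(\zeta)/H\rfloor\in\ZZ_D$. Among three cyclically consecutive cells, all nonblank labels are equal.

A \emph{vertex} is a pair $(v,z)$ with $v\in A\cup B$ and $z=(z_1,\ldots,z_P)\in Z^P$. We write $[v,z]$ for the unit vector over $\mathbb F_2$ indexed by this vertex. Vertices with $v\in A$ are coordinates for $M_1$, and vertices with $v\in B$ are coordinates for $M_2$. We write $z+_tw$ for the result of adding $w$ to the component $z_t$.

\paragraph*{The update sequence.}
Consider the rooted tree whose nodes at depth $t$ are the tuples $(j_1,\ldots,j_t)\in[T_1]\times\cdots\times[T_t]$, for $0\le t\le P$. It has $T$ leaves. Each node owns a set of elements. We traverse the tree depth-first, inserting the elements of a node on entry and deleting them on exit. The moment when all elements of a leaf have been inserted is a \emph{checkpoint}.

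\emph{Internal nodes.} Let $1\le t\le P$. The node $(j_1,\ldots,j_{t-1})$ owns a \emph{group} of $N_t$ elements of \emph{level} $t$ for each tuple $(z,u,v,g,g')$ such that
\begin{itemize}
\item $z\in Z^P$, and for each $i<t$ the $j_i$-label $\xi_i$ of $z_i$ is not blank;
\item $u\in A$, $v\in B$, and $uv\in G_t\bigl(\sum_{i<t}b^{i-1}\xi_i\bigr)$;
\item $0\le g,g'<DH$.
\end{itemize}
Each element $e$ of this group has hidden bits $x_{e,j},y_{e,j}$ for $j\in[T_t]$. Each of these bits equals one with probability $p_t$, and all hidden bits are independent. With $J=\{j\in[T_t]:\cell_j(z_t)=0\}$, the vectors of $e$ in $M_1$ and $M_2$ are
\begin{equation}\label{eq:vectors}
\sum_{j\in J}x_{e,j}\,[u,\,z+_tgw_j]
\qquad\text{and}\qquad
\sum_{j\in J}y_{e,j}\,[v,\,z+_tg'w_j].
\end{equation}

\emph{Leaves.} Fix a leaf $(j_1,\ldots,j_P)$. Call $z\in Z^P$ \emph{regular} if for every $i$ the $j_i$-label $\xi_i$ of $z_i$ is not blank. In this case let $\omega(z)=\sum_{i=1}^Pb^{i-1}\xi_i\in\ZZ_D$. Since $\xi_1$ is uniform among regular points and independent of the other labels, each value of $\omega$ is taken by exactly $\beta|Z|^P/D$ regular points. A vertex $(v,z)$ is \emph{covered} if $z$ is not regular or $v\in C(\omega(z))$. At every leaf, the number of covered vertices is
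\begin{equation}\label{eq:kappa}
\kappa=|Z|^P\bigl(\beta\sigma+(1-\beta)|A\cup B|\bigr)=\Theta(|Z|^P).
\end{equation}
The leaf owns one \emph{pendant} element for each covered vertex. Its vector is the unit vector of this vertex in the corresponding matroid, and a unit vector on a fresh coordinate in the other matroid.

In total there are $O(T_1\cdots T_{t-1}N_t|Z|^P)=O(T\kappa)$ elements of level $t$, and $T\kappa$ pendant elements. Hence the number of updates is
\begin{equation}\label{eq:U}
U=O(T\kappa)\le\exp\bigl(O(\log\Lambda\,\log\log\Lambda)\bigr).
\end{equation}

\subsection{Useful elements}

Fix the checkpoint of a leaf $(j_1,\ldots,j_P)$. A present element $e$ of level $t$ is \emph{useful} if $x_{e,j_t}=y_{e,j_t}=1$. Pendant elements are not useful.

\begin{lemma}\label{lem:cover}
A common independent set contains at most $\kappa$ elements that are not useful.
\end{lemma}
\begin{proof}
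We show that, for each element that is not useful, one of its two vectors is supported on covered vertices. This suffices: the covered vertices span a subspace for $M_1$ and a subspace for $M_2$, and their dimensions sum to $\kappa$.

The claim is clear for pendant elements. Let $e$ have level $t$ and belong to the group $(z,u,v,g,g')$.

Suppose that $\cell_{j_t}(z_t)=0$. By~\eqref{eq:shift}, every term of~\eqref{eq:vectors} with $j\ne j_t$ has a blank $j_t$-label in its $t$-th component, so its vertex is covered. As $e$ is not useful, the term with $j=j_t$ vanishes in at least one of the two vectors.

Suppose that $\cell_{j_t}(z_t)\ne0$, so that $j_t\notin J$. All points occurring in~\eqref{eq:vectors} agree with $z$ outside component $t$. By~\eqref{eq:shift}, their $t$-th components lie in three consecutive cells for direction $j_t$. Hence all regular points among them have the same value $\omega$. If there are no regular points, both vectors are supported on covered vertices. Otherwise $uv\in G_t(\omega)$ by Lemma~\ref{lem:template}(i), so $C(\omega)$ contains $u$ or $v$. The corresponding vector is supported on covered vertices.
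\end{proof}

\begin{lemma}\label{lem:opt}
If $\Lambda$ is large enough, then $\Ex\mu\ge(2-\varepsilon)\kappa$ at the checkpoint.
\end{lemma}
\begin{proof}
Take a pair $\{(u,\omega),(v,\omega')\}\in\calM$ with its index $t$, and write $\omega'=\omega+b^{t-1}a$ for an integer $a$. For each regular $z'$ with $\omega(z')=\omega$, define
\[
g=\cell_{j_t}(z'_t),\qquad z=z'+_t(-gw_{j_t}),\qquad g'=(g+Ha)\bmod DH,\qquad z''=z+_tg'w_{j_t}.
\]
By~\eqref{eq:shift}, $\cell_{j_t}(z_t)=0$ and $\cell_{j_t}(z''_t)=g'$. Thus $z''$ is regular, its $t$-th label exceeds that of $z'$ by $a$, and $\omega(z'')=\omega'$. The map $z'\mapsto z''$ is injective, because $z''$ determines $g'$, then $z$ and $g$, and then $z'$. Match $(u,z')$ with $(v,z'')$. Over all of $\calM$, this gives a matching of uncovered vertices. By~\eqref{eq:H} and~\eqref{eq:kappa}, its size is
\[
|\calM|\,\beta|Z|^P/D\ge(1-\delta)\beta\sigma|Z|^P\ge(1-\delta)^2\kappa .
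\]

For each matched pair of vertices, the level-$t$ group $(z,u,v,g,g')$ is present. It contains a useful element with probability $1-(1-p_t^2)^{N_t}\ge1-e^{-\Lambda}\ge1-\delta$. As in the previous proof, the terms of such an element with $j\ne j_t$ are covered. Modulo covered coordinates, its vectors are therefore $[u,z']$ and $[v,z'']$.

Choose one useful element for each matched pair that has one, and add all pendant elements. The pendant elements give distinct unit vectors that include all covered coordinates. Modulo these, the chosen elements give distinct unit vectors on uncovered vertices. The set is thus independent in both matroids, and its expected size is at least $\kappa+(1-\delta)^3\kappa\ge(2-\varepsilon)\kappa$.
\end{proof}

\subsection{The cost of finding useful elements}

Fix the random bits of the algorithm, and let $\Pi$ be the list of all answers it receives. Its outputs are functions of $\Pi$. The matroid $M_1$ depends only on the bits $x$, and $M_2$ only on the bits $y$. So the inputs consistent with a given $\Pi$ form a product set, and $x$ and $y$ are independent conditionally on $\Pi$.

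Let $Q$ be the number of queries. When $U\le m$, the possible values of $\Pi$ form a prefix-free code over $\{0,\ldots,m\}$, so the entropy of $\Pi$ is at most $\Ex Q\cdot\ln(m+1)$. We measure information in nats and put $\iota_{e,j}=\mathrm I(x_{e,j};\Pi)+\mathrm I(y_{e,j};\Pi)$. Since the hidden bits are independent,
\begin{equation}\label{eq:budget}
\sum_{e,j}\iota_{e,j}\le\mathrm I(x,y;\Pi)\le\Ex Q\cdot\ln(m+1).
\end{equation}

\begin{lemma}\label{lem:info}
Let $e$ have level $t$, let $j\in[T_t]$, and let $\lambda\in[0,1]$ be a function of $\Pi$. Then
\[
\Ex[\lambda\,x_{e,j}\,y_{e,j}]\le2p_t\,\Ex\lambda+4p_t\,\iota_{e,j}.
\]
\end{lemma}
\begin{proof}
Write $p=p_t$, $\bar x=\Ex[x_{e,j}\mid\Pi]$, $\bar y=\Ex[y_{e,j}\mid\Pi]$, and $\Gamma=(\bar x-p)(\bar y-p)$. Conditional independence gives $\Ex[x_{e,j}y_{e,j}\mid\Pi]=\bar x\bar y$. Hence $\Ex[\bar x\bar y]=p^2$ and $\Ex\Gamma=0$.

Let $\phi(a)$ be the relative entropy of a bit with mean $a$ from a bit with mean $p$, so that $\iota_{e,j}=\Ex[\phi(\bar x)+\phi(\bar y)]$. From $\phi(p)=\phi'(p)=0$ and $\phi''(a)\ge1/a$ we get $\phi(a)\ge(a-p)^2/(2\max\{a,p\})$. We claim that
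\begin{equation}\label{eq:negative}
-\Gamma\le4p\bigl(\phi(\bar x)+\phi(\bar y)\bigr).
\end{equation}
By symmetry, it is enough to consider $\bar x=p+a$ and $\bar y=p-a'$ with $a>0$ and $0<a'\le p$. If $a\le p$, then $aa'\le(a^2+a'^2)/2\le2p\phi(\bar x)+p\phi(\bar y)$. If $a>p$, then $\phi(\bar x)\ge a/4$, so $aa'\le ap\le4p\phi(\bar x)$. This proves~\eqref{eq:negative}.

Since $\Ex\Gamma=0$, we obtain $\Ex\max\{\Gamma,0\}=\Ex\max\{-\Gamma,0\}\le4p\,\iota_{e,j}$. Finally,
\[
\lambda\bar x\bar y=\lambda\bigl(\Gamma+p(\bar x+\bar y)-p^2\bigr)\le\max\{\Gamma,0\}+2p\lambda ,
\]
and taking expectations proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:lower}]
By~\eqref{eq:U}, we can choose $\Lambda=m^{\Omega(1/\log\log m)}$ with $U\le m$.

At a checkpoint, a common independent set has at most $V:=|A\cup B|\,|Z|^P=O(\kappa)$ elements. Indeed, apart from at most $|B|\,|Z|^P$ pendant elements, all vectors in $M_1$ lie in a space of dimension $|A|\,|Z|^P$. We may therefore replace every larger output at a checkpoint by the empty set.

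Let $S$ be the number of useful elements in the output, summed over all checkpoints. Consider an element $e$ of level $t$ and an index $j\in[T_t]$. There are $W_t$ checkpoints at which $e$ is present and $j_t=j$. Let $\lambda_{e,j}$ be the fraction of them at which $e$ is in the output. Then, with $t$ denoting the level of $e$,
\[
S=\sum_{e,j}W_t\lambda_{e,j}x_{e,j}y_{e,j}
\qquad\text{and}\qquad
\sum_{e,j}W_t\lambda_{e,j}\le TV .
\]
Apply Lemma~\ref{lem:info} and~\eqref{eq:budget}, using $p_t\le1/\Lambda$ in the first term and $p_tW_t=1/\Lambda$ in the second. This gives
\begin{equation}\label{eq:S}
\Ex S\le\frac{2TV}\Lambda+\frac{4\ln(m+1)}\Lambda\,\Ex Q .
\end{equation}
The inequality remains true after averaging over the random bits of the algorithm.

On the other hand, the approximation guarantee and Lemmas~\ref{lem:cover} and~\ref{lem:opt} give
\[
T\kappa+\Ex S\ge(1/2+\varepsilon)(2-\varepsilon)T\kappa\ge(1+\varepsilon)T\kappa .
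\]
For large $\Lambda$ we have $2V/\Lambda\le\varepsilon\kappa/2$. Then~\eqref{eq:S} and~\eqref{eq:U} imply
\[
\frac{\Ex Q}{U}\ge\frac{\varepsilon\Lambda T\kappa}{8U\ln(m+1)}=\Omega\left(\frac{\Lambda}{\log m}\right)=m^{\Omega(1/\log\log m)}.
\]
Some fixed choice of the hidden bits attains at least this expectation.
\end{proof}

\paragraph*{AI disclosure.}
This paper, including its proofs, was written by an AI system.

\appendix

\section{An auction that tolerates deletions}\label{app:auction}

This appendix contains the proof of Lemma~\ref{lem:auction}. The procedure follows Blikstad and Tu~\cite{bt}. Each element has an auxiliary load $\ell_e$, initially zero, and two weights
\[
p_e=h-\lceil\ell_e/2\rceil,\qquad q_e=\lfloor\ell_e/2\rfloor .
\]
Thus $h-1\le p_e+q_e\le h$. An element with $p_e=0$ is filtered. One \emph{round} consists of the following steps, with ties broken by a fixed order.
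\begin{itemize}
\item Run the greedy algorithm in $N_1$ on the unfiltered elements, by decreasing $p$. Run it in $N_2$ on all elements, by decreasing $q$. A deleted element is removed from both solutions immediately. Let $S_1,S_2$ be the solutions at the end of the round.
\item If $|S_1\setminus S_2|\le n/h$, return $S_1\cap S_2$. Otherwise increase $\ell_e$ by one for each $e\in S_1\setminus S_2$.
\end{itemize}
Because of the filter, no load exceeds $2h-1$, and all weights lie in $[0,h]$. Every round but the last makes more than $n/h$ increments. So there are at most $2h^2+1$ rounds, each with at most $2n$ queries.

\paragraph*{Comparison with exact bases.}
Fix a round, and let $d'$ be the number of deletions in it. Let $B_1,B_2$ be the bases that the round would compute if there were no deletions during it. An element belongs to $B_i$ exactly when it takes part in the $i$-th scan and is not spanned by its predecessors in that scan. Hence every surviving element of $B_i$ lies in $S_i$. Also $|S_i|\le|B_i|$, and therefore
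\begin{equation}\label{eq:close}
|B_i\setminus S_i|\le d'\qquad\text{and}\qquad|S_i\setminus B_i|\le d'.
\end{equation}
In particular, $Y=S_1\setminus S_2$ is disjoint from $B_2$, and $|Y\setminus B_1|\le d'$.

Call an element \emph{bad} if it lies in $B_2\setminus B_1$ and has positive load. No element is bad in the first round. We claim that the next round, if there is one, has at most $2d'$ more bad elements than the current one.

First apply the load increments on the ground set from the start of the round, and let $B_1',B_2'$ be the new exact bases. Write $Y=Y_p\sqcup Y_q$, where the increment lowers $p$ on $Y_p$ and raises $q$ on $Y_q$. An element outside $Y_p$ can only lose predecessors in the first scan. An element outside $Y_q$ can only gain predecessors in the second scan. So $B_1'\supseteq B_1\setminus Y_p$ and $B_2'\subseteq B_2\cup Y_q$. Since $B_2\cup Y_q$ is disjoint from $Y_p$,
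\[
B_2'\setminus B_1'\subseteq(B_2\setminus B_1)\cup(Y_q\setminus B_1).
\]
Loads on $B_2$ did not change, so the increments create at most $d'$ bad elements.

Now apply the $d'$ deletions one at a time. Each leaves all other elements of both exact bases in place, and adds at most one element to the second base. So each creates at most one bad element. This proves the claim.

\paragraph*{The last round.}
Let $d_0$ be the number of deletions before the last round, so that $d=d_0+d'$. At the start of this round there are at most $2d_0$ bad elements, and there is a common independent set $O$ with $|O|\ge\nu-d_0$. The bases $B_1,B_2$ have maximum weight, and filtered elements have $p_e=0$. Hence
\[
(h-1)|O|\le p(O)+q(O)\le p(B_1)+q(B_2)\le(p+q)(B_1)+q(B_2\setminus B_1)\le h|B_1|+2hd_0 .
\]
It follows that $|B_1|\ge\nu-n/h-3d_0$. By~\eqref{eq:close} and the stopping rule,
\[
|S_1\cap S_2|\ge|B_1|-d'-n/h\ge\nu-2n/h-3d .
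\]
This proves Lemma~\ref{lem:auction}.\qed

\section{Construction of the template}\label{app:template}

This appendix contains the proof of Lemma~\ref{lem:template}. Fix an integer $q$ with $q/(q+1)>1-\delta$, and let $n=2q+1$. We let $P$ tend to infinity with $q$ fixed, and put $N=P^4$. We use two standard facts about the simple random walk on $\{0,\ldots,n\}$ absorbed at both ends. Starting from $a\le\theta$, it reaches $\theta$ before $0$ with probability $a/\theta$. Starting from $1$, its expected absorption time is $n-1$.

\paragraph*{Coupled walks.}
For $0\le t\le P$, a \emph{$t$-block} is a set of $N^t$ strings in $[N]^P$ that agree in their last $P-t$ coordinates. For $t\ge1$, a $t$-block is a union of $N$ different $(t-1)$-blocks, and we give it an independent uniform sign. Let $b=2^{N^P}$. We read the signs of the $t$-blocks from the $t$-th least significant base-$b$ digit of a uniform $\omega\in\ZZ_D$.

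Let $A$ and $B$ be disjoint copies of $[P]\times[N]^P$, and call their members \emph{particles}. The particle $(\tau,a)$ belongs to the blocks containing $a$. It is born at time $\tau$, at position $1$ if it is in $A$ and at position $n-1$ if it is in $B$. For $\tau\le t\le P$, between times $t$ and $t+1$ it moves by the sign of its $t$-block, unless it is at $0$ or $n$. Each particle on its own performs the absorbed simple random walk.

The graph $G_t(\omega)$ joins $u\in A$ and $v\in B$ if both are born by time $t$, belong to the same $t$-block, and have the same position at time $t$. Positions at time $t$ depend only on the first $t-1$ digits, which proves~(i).

Let $C(\omega)$ consist of the particles of $A$ that are not at $0$ at time $P+1$, and the particles of $B$ that are not at $n$ at time $P+1$. The endpoints of an edge of $G_t(\omega)$ use the same signs from time $t$ on, so they finish at the same position. At least one of them lies in $C(\omega)$, which proves~(ii).

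Imagine each walk continued beyond time $P+1$. A particle of $C(\omega)$ is either absorbed at the far end, which has probability $1/n$, or not yet absorbed at time $P+1$. Summed over the birth times, the probability of the second event is at most the expected absorption time. Hence
\begin{equation}\label{eq:coversize}
0<\Ex|C(\omega)|\le2N^P\left(\frac Pn+n\right)=(1+o(1))\frac{2PN^P}{n}.
\end{equation}

\paragraph*{The matching.}
Fix a time $t$ with $\sqrt P\le t\le P-\sqrt P$, a $t$-block, a position $\theta\in\{1,\ldots,n-1\}$, and a residue modulo $b^{t-1}$. We consider only particles of this block and values of $\omega$ with this residue.
\begin{itemize}
\item A pair $(u,\omega)$ with $u\in A$ is a \emph{left candidate} if $u$ first visits $\theta$ at time $t$, never visits $\theta+1$, and is at $0$ at time $P+1$.
\item A pair $(v,\omega')$ with $v\in B$ is a \emph{right candidate} if $v$ first visits $\theta$ at time $t$, never visits $\theta-1$, and is at $n$ at time $P+1$.
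\end{itemize}
Every left candidate and every right candidate form a pair of the kind allowed in~(iii). Add to $\calM$ as many disjoint such pairs as possible. A candidate determines $\theta$ as the extreme position of its walk, and then it determines $t$, the block and the residue. So the pairs obtained from different choices are disjoint.

Let $X$ and $Y$ be the numbers of left and right candidates, divided by $N^t$ and by the number $D/b^{t-1}$ of values of $\omega$ with the given residue. View them as functions of a uniform residue. Summing over birth times and using the Markov property, we get
\[
\Ex X=\Pr[\text{a walk from $1$ visits $\theta$ within $t-1$ steps}]\cdot\pi ,
\]
where $\pi$ is the probability that a walk from $\theta$ reaches $0$ within $P+1-t$ steps without visiting $\theta+1$. Uniformly over our range of $t$, this product tends to $1/(\theta(\theta+1))$.

Moreover, $X$ equals $\pi N^{-t}$ times the number of particles of $A$ in the block that first visit $\theta$ at time $t$. Up to time $t$, the $N$ constituent $(t-1)$-blocks use disjoint sets of signs. Thus $X$ is an average of $N$ independent variables with values in $[0,P]$, and its standard deviation is at most $P/\sqrt N=1/P$. The same holds for $Y$ with $n-\theta$ in place of $\theta$. Writing $\bar\theta=\max\{\theta,n-\theta\}$, we obtain
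\[
\Ex\min\{X,Y\}\ge\frac1{\bar\theta(\bar\theta+1)}-o(1).
\]
Now sum over the $(1-o(1))P$ times $t$, the $N^{P-t}$ blocks for each $t$, and all positions $\theta$:
\[
\frac{|\calM|}D\ge(1-o(1))\,PN^P\cdot2\sum_{\theta=q+1}^{n-1}\frac1{\theta(\theta+1)}
=(1-o(1))\,\frac{2PN^P}{n}\cdot\frac q{q+1}.
\]
Comparing this with~\eqref{eq:coversize} proves~(iii) for all sufficiently large $P$.\qed

\end{document}
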